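\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}

\begin{document}
\title{The Lindel\"of, Menger, Hurewicz, and Rothberger properties are $t$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if $C_p(Y)$ embeds topologically in $C_p(X)$, then $Y$ is Lindel\"of, Menger, Hurewicz, Rothberger, or indestructibly Lindel\"of whenever $X$ is. This answers two questions of Arhangel'ski\u{\i}.
\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{(2020) Mathematics Subject Classification. Primary 54C35, 54D20; Secondary 54A25, 54C60.}
\footnotetext{Key words and phrases: Lindel\"of, Menger, Hurewicz, Rothberger, Alster, indestructible, function space, $t$-equivalence.}}

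\section{Introduction}

A basic problem about $C_p(X)$, the space of continuous real-valued functions on $X$ with the topology of pointwise convergence, is to decide which properties of $X$ its topology determines. See \cite{Arh90}, \cite{Arh92}, \cite{Tkachuk}. For covering properties, the classical answers concern all finite powers at once. Thus $C_p(X)$ has countable tightness if and only if every $X^n$ is Lindel\"of, and countable fan tightness if and only if every $X^n$ is Menger \cite{Arh92}. Neither covering property is preserved by squares, and Arhangel'ski\u{\i} asked whether the topology of $C_p(X)$ determines if $X$ itself is Lindel\"of, and if $X$ itself is Menger. See the works just cited and \cite{Krupski}. We shall answer both questions affirmatively, in ZFC.

All spaces are non-empty and Tychonoff. The \emph{Lindel\"of number} $\ell(X)$ is the least infinite $\kappa$ such that every open cover of $X$ has a subcover of size $\leq\kappa$.

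\begin{defn}
$X$ and $Y$ are \emph{$t$-equivalent} if $C_p(X)$ and $C_p(Y)$ are homeomorphic, and \emph{$l$-equivalent} if these spaces are linearly homeomorphic. A property is \emph{$t$-invariant} if $t$-equivalence preserves it.
\end{defn}

\begin{defn}
A \emph{selection} from a sequence $\{\mc U_n\}_{n<\omega}$ of open covers is a sequence $\{U_n\}_{n<\omega}$ with $U_n\in\mc U_n$. A space is \emph{Rothberger} if every sequence of open covers has a selection which covers. It is \emph{Menger} if this holds whenever the $\mc U_n$'s are closed under finite unions. It is \emph{Hurewicz} if, for covers of the latter kind, there is always a selection such that each point lies in all but finitely many $U_n$'s.
\end{defn}

\begin{defn}[\cite{Alster}]
A space is \emph{Alster} if a family of $G_\delta$'s has a countable subcover whenever each compact set is included in a member of the family.
\end{defn}

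All four properties imply Lindel\"of. The closest earlier results we know of are the following. Our proofs do not depend on them.

\begin{lem}[\cite{Velichko}, \cite{Bouziad}]\label{old1}
If $X$ and $Y$ are $l$-equivalent, then $\ell(X)=\ell(Y)$.
\end{lem}

\begin{lem}[\cite{Zdomskyy}, \cite{Krupski}]\label{old2}
The Hurewicz and Menger properties are preserved by $l$-equivalence.
\end{lem}

\begin{lem}[\cite{Okunev89}, \cite{Okunev97}]
$\sigma$-compactness and the hereditary Lindel\"of number are $t$-invariant.
\end{lem}

The countable case of Lemma \ref{old1} is Velichko's and the general case is Bouziad's. Arbit \cite{Arbit} extended it to uniform homeomorphisms, for Lindel\"of numbers above the continuum. In Lemma \ref{old2}, the Hurewicz case is Zdomskyy's, and the Menger case is Krupski's, following partial results in \cite{Zdomskyy} and \cite{Sakai}. For arbitrary homeomorphisms, Okunev \cite{Okunev89}, \cite{Okunev11} describes $Y$ in terms of the finite powers of $X$. We need a description in terms of $X$ alone.

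We find one by way of the theorem of Aurichi and Tall \cite{AT} that Alster spaces are Menger. Their idea is to encode all selections from a sequence of covers in one family of $G_\delta$'s, take a countable subcover, and diagonalize. In Section 2 we show that this still works when the compact sets are replaced by images of a fixed space $X$. In Section 3 we show that a topological embedding of $C_p(Y)$ in $C_p(X)$ makes $Y$ Alster in this relative sense. Sections 4 and 5 deal with forcing and with metrizable images.

\section{Relatively Alster spaces}

No function spaces appear in this section. Its main result is Theorem \ref{select}.

\begin{defn}
An \emph{usco} from $X$ to $Y$ is a map $\Phi$ assigning to each $x\in X$ a compact, possibly empty, $\Phi(x)\subseteq Y$, such that $\{x:\Phi(x)\subseteq U\}$ is open for every open $U\subseteq Y$. We write $\Phi[F]$ for $\bigcup_{x\in F}\Phi(x)$. A family $\mc G$ of subsets of $Y$ \emph{captures} $\Phi$ if $X$ is the union of countably many closed sets $F$ such that $\Phi[F]$ is included in a member of $\mc G$.
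\end{defn}

\begin{defn}
$Y$ is \emph{Alster over $X$} if every family of $G_\delta$'s of $Y$ which captures all uscos from $X$ to $Y$ includes a cover of $Y$ of size $\leq\ell(X)$. It is \emph{finitely Alster over $X$} if the same is true of every family of $G_\delta$'s which captures all the finite-valued uscos.
\end{defn}

The second property implies the first. The Alster spaces are exactly those which are Alster over a point.

Given an usco $\Phi$ from $X$ to $Y$ and an open cover $\mc U$ of $Y$, put
\[
\Phi^*\mc U=\{O\subseteq X: O\text{ is open and }\Phi[\overline O]\subseteq U\text{ for some }U\in\mc U\}.
\]
If each value of $\Phi$ is included in a member of $\mc U$, then $\Phi^*\mc U$ covers $X$, by regularity. In particular, if $\mc U$ is closed under finite unions, then $\Phi^*\mc U$ is an open cover of $X$ closed under finite unions.

\begin{lem}\label{number}
If $Y$ is Alster over $X$, then $\ell(Y)\leq\ell(X)$.
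\end{lem}

\begin{proof}
Let $\kappa=\ell(X)$ and let $\mc U$ be an open cover of $Y$, which we may take to be closed under finite unions. Let $\mc G$ consist of all unions of at most $\kappa$ members of $\mc U$. For each usco $\Phi$, the cover $\Phi^*\mc U$ has a subcover of size $\leq\kappa$, so $\Phi[X]$ is included in a member of $\mc G$. Hence $Y$ is covered by at most $\kappa$ members of $\mc G$, and so by at most $\kappa$ members of $\mc U$.
\end{proof}

When $X$ is a point, part (a) below is the theorem of Aurichi and Tall, and part (b) is its strengthening in \cite{Tall} and \cite{TT}. The diagonalizations are adapted from \cite{AT} and \cite{TT}.

\begin{thm}\label{select}
Suppose $Y$ is Alster over $X$.
\begin{enumerate}
\item[(a)] If $X$ is Menger, so is $Y$.
\item[(b)] If $X$ is Hurewicz, so is $Y$.
\item[(c)] If $X$ is Rothberger and $Y$ is finitely Alster over $X$, then $Y$ is Rothberger.
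\end{enumerate}
\end{thm}

\begin{proof}
In each case $\ell(X)=\aleph_0$. Let $\{\mc U_n\}_{n<\omega}$ be open covers of $Y$, closed under finite unions in cases (a) and (b). Partition $\omega$ into infinite sets $I_k$, $k<\omega$.

(a) Let $\mc G$ consist of the $G_\delta$'s
\[
\bigcap_{k<\omega}\ \bigcup_{n\in I_k}U_n,
\]
where $\{U_n\}_{n<\omega}$ ranges over all selections. Let $\Phi$ be an usco. For each $k$, the Menger property applied to $\{\Phi^*\mc U_n\}_{n\in I_k}$ gives $U_n\in\mc U_n$, $n\in I_k$, which cover $\Phi[X]$. So $\Phi[X]$ is included in a member of $\mc G$, and $\mc G$ captures $\Phi$.

There are therefore $G_k\in\mc G$, $k<\omega$, covering $Y$. Say $G_k$ comes from the selection $\{U^k_n\}_{n<\omega}$. Put $V_n=U^k_n$ for $n\in I_k$. Then $G_k\subseteq\bigcup_{n\in I_k}V_n$, so the selection $\{V_n\}_{n<\omega}$ covers $Y$.

(b) This time let $\mc G$ consist of the sets $\bigcap_{n\geq k}U_n$, where $k<\omega$ and $\{U_n\}_{n<\omega}$ is a selection. Given an usco $\Phi$, choose $O_n\in\Phi^*\mc U_n$ so that each point of $X$ is in all but finitely many $O_n$'s. Choose $U_n\in\mc U_n$ including $\Phi[\overline{O_n}]$. The closed sets $F_k=\bigcap_{n\geq k}\overline{O_n}$ cover $X$, and $\Phi[F_k]\subseteq\bigcap_{n\geq k}U_n$. So $\mc G$ captures $\Phi$.

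Thus $Y$ is covered by members $\bigcap_{n\geq k_i}U^i_n$ of $\mc G$, $i<\omega$. Put $V_n=\bigcup_{i\leq n}U^i_n\in\mc U_n$. A point of the $i$th member is in $V_n$ for all $n\geq\max\{i,k_i\}$.

(c) Define $\mc G$ as in (a). Let $\Phi$ be a finite-valued usco, and fix $k$. Partition $I_k$ into infinite sets $J_i$, $i<\omega$, and let $\mc V_i$ consist of all unions $\bigcup_{n\in J_i}U_n$ with $U_n\in\mc U_n$. Every finite subset of $Y$ is included in a member of $\mc V_i$, so each $\Phi^*\mc V_i$ covers $X$. The Rothberger property applied to these covers gives $U_n\in\mc U_n$, $n\in I_k$, which cover $\Phi[X]$. Since $k$ was arbitrary, $\mc G$ captures $\Phi$. Now finish as in (a).
\end{proof}

\section{Function spaces}

Theorem \ref{main} is the central result of the paper, and Corollary \ref{invariant} answers Arhangel'ski\u{\i}'s questions. For the sake of later sections, we allow the embedding to be defined on only part of $C_p(Y)$. We write $\supp h$ for the closure of $\{y:h(y)\neq0\}$.

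\begin{defn}
A set $R$ of continuous functions from $Y$ to $[0,1]$ is \emph{rich} if it is closed under products and under $h\mapsto1-h$, and whenever $E\subseteq U\subseteq Y$ with $E$ finite and $U$ open, some $h\in R$ equals $1$ on $E$ and has $\supp h\subseteq U$. We regard $R$ as a subspace of $C_p(Y)$.
\end{defn}

A rich set contains the constants $0$ and $1$, as one sees by taking $E=U=\emptyset$. The set of all continuous functions from $Y$ to $[0,1]$ is rich.

\begin{thm}\label{main}
Suppose some rich subset of $C_p(Y)$ embeds topologically in $C_p(X)$. Then for every space $Z$, $Y\times Z$ is finitely Alster over $X\times Z$.
\end{thm}

Fix a rich $R$ and an embedding $\psi:R\to C_p(X)$. After a translation in $C_p(X)$, we may assume $\psi(0)=0$. The letter $m$ will range over the positive integers. For $g,h\in R$, let
\[
O(g,h,m)=\{x\in X:|\psi(gh)(x)-\psi(g)(x)|<1/m\}.
\]
This is an open subset of $X$. For $H\subseteq R$, let $\Gamma(H)\subseteq R$ be the set of finite products of functions $1-h$ with $h\in H$. Repeated factors are allowed, as is the empty product $1$.

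We need three lemmas. The first gives a way to cover $X$ by sets $O(g,h,m)$. The second shows that functions with a common zero cannot supply all the covers we shall ask for.

\begin{lem}\label{finite}
For all $g\in R$, $m$, and $x\in X$, there is a finite $E\subseteq Y$ such that $x\in O(g,h,m)$ whenever $h\in R$ equals $1$ on $E$.
\end{lem}

\begin{proof}
The map $f\mapsto\psi(f)(x)$ is continuous at $g$. So there is a finite $E$ such that $|\psi(f)(x)-\psi(g)(x)|<1/m$ for each $f\in R$ which agrees with $g$ on $E$. Take $f=gh$.
\end{proof}

\begin{lem}\label{key}
Suppose $y\in Y$, $H\subseteq R$, and $h(y)=0$ for all $h\in H$. Then there are $g\in\Gamma(H)$ and $m$ such that $\{O(g,h,m):h\in H\}$ does not cover $X$.
\end{lem}

\begin{proof}
Since $\psi^{-1}$ is continuous at $0$, there are a finite $A\subseteq X$ and an $m$ such that, for $f\in R$,
\begin{equation}\label{e1}
|\psi(f)|<2/m\text{ on }A\quad\text{implies}\quad f(y)<1.
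\end{equation}
Since $\psi$ is continuous at $0$, there are a finite $B\subseteq Y$ and a $\delta>0$ such that, for $f\in R$,
\begin{equation}\label{e2}
f<\delta\text{ on }B\quad\text{implies}\quad|\psi(f)|<1/m\text{ on }A.
\end{equation}
Let $B'$ be the set of those $b\in B$ at which some member of $H$ is positive. For each $b\in B'$, choose such a member $h_b$. Let
\[
g=\prod_{b\in B'}(1-h_b)^N\in\Gamma(H),
\]
with $N$ so large that $g<\delta$ on $B'$. Since $g(y)=1$, by (\ref{e1}) there is an $x\in A$ with $|\psi(g)(x)|\geq2/m$.

Now let $h$ be any member of $H$. Then $gh\leq g<\delta$ on $B'$, and $gh=0$ on $B\smallsetminus B'$. By (\ref{e2}), $|\psi(gh)(x)|<1/m$. Hence $x\notin O(g,h,m)$.
\end{proof}

\begin{rem}
These two lemmas already settle the Lindel\"of question. Let $X$ be Lindel\"of and $\mc U$ an open cover of $Y$. Call $h\in R$ \emph{small} if finitely many members of $\mc U$ cover $\supp h$. By Lemma \ref{finite}, for each $g$ and $m$ the sets $O(g,h,m)$ with $h$ small cover $X$, so countably many of them do. Closing off in $\omega$ steps, we get a countable set $H$ of small functions such that $\{O(g,h,m):h\in H\}$ covers $X$ for all $g\in\Gamma(H)$ and all $m$. By Lemma \ref{key}, the members of $H$ have no common zero. Their supports therefore cover $Y$, and $\mc U$ has a countable subcover.
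\end{rem}

Closing off in this manner, with test functions which are small on the part of $Y$ already covered, is modelled on the linear arguments of \cite{Velichko} and \cite{Bouziad}. The maps we define next are related to the supports Okunev \cite{Okunev97} attaches to a non-linear map. For $g\in R$ and $x\in X$, let
\[
\Phi_{g,m}(x)=\bigcap\{\supp h: h\in R\text{ and }x\in O(g,h,m)\}.
\]
The family being intersected is non-empty, since $O(g,1,m)=X$. For a non-empty finite $K\subseteq R$, write
\[
O(g,K,m)=\bigcap_{h\in K}O(g,h,m),\qquad S(K)=\bigcap_{h\in K}\supp h.
\]
Thus $\Phi_{g,m}(x)\subseteq S(K)$ for every $x\in O(g,K,m)$.

\begin{lem}\label{usco}
Each $\Phi_{g,m}(x)$ is finite. If $U\supseteq\Phi_{g,m}(x)$ is open, there is a non-empty finite $K\subseteq R$ with $x\in O(g,K,m)$ and $S(K)\subseteq U$. Consequently $\Phi_{g,m}$ is a finite-valued usco.
\end{lem}

\begin{proof}
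Let $E$ be as in Lemma \ref{finite}. If $y\notin E$, some $h\in R$ equals $1$ on $E$ and has $y\notin\supp h$. So $\Phi_{g,m}(x)\subseteq E$.

For each $e\in E\smallsetminus U$ we have $e\notin\Phi_{g,m}(x)$, so there is an $h_e\in R$ with $x\in O(g,h_e,m)$ and $e\notin\supp h_e$. The open set
\[
U'=U\cup\bigcup_{e\in E\smallsetminus U}(Y\smallsetminus\supp h_e)
\]
includes $E$. Take $h'\in R$ equal to $1$ on $E$, with $\supp h'\subseteq U'$. Then $x\in O(g,h',m)$, and $K=\{h'\}\cup\{h_e:e\in E\smallsetminus U\}$ is as required. Finally, $\Phi_{g,m}$ maps the neighbourhood $O(g,K,m)$ of $x$ into $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\kappa=\ell(X\times Z)$, and put
\[
\Theta_{g,m}(x,z)=\Phi_{g,m}(x)\times\{z\}.
\]
Suppose $W\supseteq\Theta_{g,m}(x,z)$ is open in $Y\times Z$. As $\Phi_{g,m}(x)$ is finite, there are open $U\supseteq\Phi_{g,m}(x)$ and $V\ni z$ with $U\times V\subseteq W$. By Lemma \ref{usco}, there is then a non-empty finite $K\subseteq R$ such that
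\begin{equation}\label{e3}
(x,z)\in O(g,K,m)\times V\quad\text{and}\quad S(K)\times V\subseteq W.
\end{equation}
In particular, $\Theta_{g,m}$ is a finite-valued usco from $X\times Z$ to $Y\times Z$.

Let $\mc G$ be a family of $G_\delta$'s of $Y\times Z$ which captures every $\Theta_{g,m}$. Fix $g$ and $m$ for the moment. Choose closed sets $F_i$ covering $X\times Z$, and $G_i\in\mc G$, $i<\omega$, such that $\Theta_{g,m}[F_i]\subseteq G_i$. Write $G_i=\bigcap_{j<\omega}W_{ij}$, with each $W_{ij}$ open. Since $F_i$ is closed, (\ref{e3}) gives, for each $i$ and $j$, a set $P_{ij}$ of at most $\kappa$ pairs $(K,V)$ such that the open sets $O(g,K,m)\times V$ cover $F_i$ and each $S(K)\times V$ is included in $W_{ij}$. Let $H(g,m)$ be the union of all the $K$'s which occur in the $P_{ij}$'s, and let $\mc G(g,m)=\{G_i:i<\omega\}$. Note that $|H(g,m)|\leq\kappa$.

\medskip
\noindent\textbf{Claim.} \emph{If $(y,z)\notin\bigcup\mc G(g,m)$, then the sets $O(g,h,m)$ with $h\in H(g,m)$ and $h(y)=0$ cover $X$.}
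\medskip

Given $x\in X$, take $i$ with $(x,z)\in F_i$, and then $j$ with $(y,z)\notin W_{ij}$. Take $(K,V)\in P_{ij}$ with $(x,z)\in O(g,K,m)\times V$. Since $z\in V$ and $S(K)\times V\subseteq W_{ij}$, we have $y\notin S(K)$. So some $h\in K$ vanishes at $y$, and $x\in O(g,h,m)$. This proves the Claim.

Now let $H_0=\emptyset$, let
\[
H_{n+1}=H_n\cup\bigcup\{H(g,m):g\in\Gamma(H_n),\ m\geq1\},
\]
and let $H=\bigcup_{n<\omega}H_n$. Then $|\Gamma(H)|\leq\kappa$. Each $g\in\Gamma(H)$ lies in some $\Gamma(H_n)$, so $H(g,m)\subseteq H$ for every $m$. The family
\[
\mc G'=\bigcup\{\mc G(g,m):g\in\Gamma(H),\ m\geq1\}
\]
has size $\leq\kappa$. Suppose it fails to cover some $(y,z)$, and let $H'=\{h\in H:h(y)=0\}$. Since $\Gamma(H')\subseteq\Gamma(H)$, the Claim shows that $\{O(g,h,m):h\in H'\}$ covers $X$ for all $g\in\Gamma(H')$ and all $m$. This contradicts Lemma \ref{key}.
\end{proof}

Combining Theorem \ref{main} with Lemma \ref{number} and Theorem \ref{select}, we have:

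\begin{thm}\label{transfer}
Suppose $C_p(Y)$ embeds topologically in $C_p(X)$, and let $Z$ be any space. Then $\ell(Y\times Z)\leq\ell(X\times Z)$. If $X\times Z$ is Menger, Hurewicz, or Rothberger, then $Y\times Z$ has the same property.
\end{thm}

\begin{cor}\label{invariant}
If $X$ and $Y$ are $t$-equivalent, then $\ell(X)=\ell(Y)$. The Lindel\"of, Menger, Hurewicz, and Rothberger properties are $t$-invariant.
\end{cor}

\begin{proof}
Let $Z$ be a point, and apply Theorem \ref{transfer} in both directions.
\end{proof}

We can also treat the finite powers one at a time.

\begin{cor}\label{powers}
Suppose $C_p(Y)$ embeds topologically in $C_p(X)$, and $1\leq n<\omega$. Then $\ell(Y^n)\leq\ell(X^n)$. If $X^n$ is Menger, Hurewicz, or Rothberger, then $Y^n$ has the same property.
\end{cor}

\begin{proof}
Apply Theorem \ref{transfer} with $Z=Y^k\times X^{n-k-1}$, for $k=0,\dots,n-1$ in turn.
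\end{proof}

\section{Indestructibly Lindel\"of spaces}

In a forcing extension, a ground model space is given the topology generated by its ground model open sets. Forcing may add continuous functions, and we have no reason to expect a homeomorphism of function spaces to extend to them. The old functions, however, are enough for Theorem \ref{main}.

\begin{defn}[\cite{Tall95}]
A space is \emph{indestructibly Lindel\"of} if every countably closed partial order forces it to be Lindel\"of.
\end{defn}

\begin{thm}\label{forcing}
Suppose $C_p(Y)$ embeds topologically in $C_p(X)$. Then the conclusions of Theorem \ref{transfer} hold in every forcing extension, for every space $Z$ of that extension.
\end{thm}

\begin{proof}
In the ground model, let $R$ be the set of all continuous functions from $Y$ to $[0,1]$, and let $\psi$ embed $R$ in $C_p(X)$. Pass to the extension. Old continuous functions are still continuous, old closed sets are still closed, and $X$ and $Y$ are still Tychonoff. If $E\subseteq U\subseteq Y$ with $E$ finite and $U$ open, there is an old open set between $E$ and $U$. So $R$ is still rich.

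The topologies of $R$ and of $\psi[R]$ have bases defined by finitely many points and rational intervals, and these bases are the same in both models. Hence $\psi$ is still a homeomorphism of $R$ onto the subspace $\psi[R]$ of $C_p(X)$. Now apply Theorem \ref{main}, Lemma \ref{number}, and Theorem \ref{select} in the extension.
\end{proof}

\begin{cor}
If $C_p(Y)$ embeds topologically in $C_p(X)$ and $X$ is indestructibly Lindel\"of, so is $Y$. In particular, ``indestructibly Lindel\"of'' is $t$-invariant.
\end{cor}

\section{Metrizable images}

A metrizable Alster space is a countable union of compact sets \cite{Alster}. In our setting too, the $G_\delta$'s can be dispensed with in the separable metrizable case. We use the standard fact that a continuous surjection $q:X\to X_0$ induces an embedding $u\mapsto u\circ q$ of $C_p(X_0)$ in $C_p(X)$.

\begin{thm}\label{metric}
Suppose $C_p(Y)$ embeds topologically in $C_p(X)$, and $Y_0$ is a separable metrizable continuous image of $Y$. Then there are a separable metrizable continuous image $X_0$ of $X$, and countably many finite-valued uscos from $X_0$ to $Y_0$ whose images cover $Y_0$.
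\end{thm}

\begin{proof}
Take a countable base for $Y_0$ which contains $\emptyset$ and is closed under finite unions. For each pair $B,B'$ of its members with $\overline B\subseteq B'$, choose a continuous function into $[0,1]$ which is $1$ on $B$ and $0$ off $B'$. Closing under products and $h\mapsto1-h$, we get a countable rich $R\subseteq C_p(Y_0)$.

Since $C_p(Y_0)$ embeds in $C_p(Y)$, there is an embedding $\psi:R\to C_p(X)$ with $\psi(0)=0$. Define $q:X\to\mathbb R^R$ by $q(x)=\langle\psi(f)(x):f\in R\rangle$, and let $X_0=q[X]$. Let $\psi_0(f)$ be the projection of $X_0$ to the $f$th coordinate. Then $\psi(f)=\psi_0(f)\circ q$, so $\psi_0$ embeds $R$ in $C_p(X_0)$, and $\psi_0(0)=0$.

Form the countably many uscos $\Phi_{g,m}$ from $\psi_0$. Given $y\in Y_0$, apply Lemma \ref{key} to $H=\{h\in R:h(y)=0\}$. We get $g$, $m$, and $x\in X_0$ such that $h(y)\neq0$ for every $h\in R$ with $x\in O(g,h,m)$. Then $y\in\Phi_{g,m}(x)$.
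\end{proof}

\begin{defn}
A space is \emph{projectively} Menger (Hurewicz, Rothberger) if all its separable metrizable continuous images are Menger (Hurewicz, Rothberger).
\end{defn}

\begin{cor}
If $C_p(Y)$ embeds topologically in $C_p(X)$ and $X$ is projectively Menger (Hurewicz, Rothberger), so is $Y$.
\end{cor}

\begin{proof}
A family which captures the countably many uscos of Theorem \ref{metric} includes a countable cover of $Y_0$. So $Y_0$ is finitely Alster over $X_0$, and Theorem \ref{select} applies.
\end{proof}

That ``projectively Hurewicz'' is $t$-invariant is due to Osipov \cite{Osipov}. That ``projectively Menger'' is preserved by $l$-equivalence is due to Krupski \cite{Krupski}.

\section{Examples and problems}

The following examples indicate the scope of our results.

\begin{enumerate}
\item $[0,1]$ and $\mathbb R$ are $t$-equivalent \cite{GK}. So compactness cannot be added to the list in Corollary \ref{invariant}, and ``countably many'' cannot be replaced by ``finitely many'' in Theorem \ref{metric}.
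\item For each $n\geq1$ there is an $X$ with $X^n$ Lindel\"of and $X^{n+1}$ not \cite{Przymusinski}. By Theorem \ref{transfer}, $C_p(X^{n+1})$ does not embed in $C_p(X^n)$, although the two spaces have the same tightness, namely $\sup_k\ell(X^k)$.
\item The space $\mathbb P$ of irrationals is not Menger. So $C_p(\mathbb P)$ does not embed in $C_p(X)$ for any Menger $X$, whatever the behaviour of $X^2$.
\item Every space is a continuous image of a discrete one. So embeddings of function spaces do not transfer paracompactness or the $D$ property.
\end{enumerate}

Recall that a space is $D$ if, whenever an open neighbourhood is assigned to each point, the neighbourhoods of the points of some closed discrete set cover. Menger spaces are $D$ \cite{Aurichi}, so by Corollary \ref{invariant} every space $t$-equivalent to a Menger space is $D$. On the other hand, Tsaban \cite{Tsaban} has constructed from $CH$ a regular Lindel\"of space which is not $D$. We leave two questions:

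{\it
\begin{enumerate}
\item Is every space $t$-equivalent to a Lindel\"of $D$-space a $D$-space?
\item If $X$ is Lindel\"of (Menger) and $C_p(Y)$ is a continuous open image of $C_p(X)$, must $Y$ be Lindel\"of (Menger)?
\end{enumerate}
}

\end{document}
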